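\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\bU}{\mathbb U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\sE}{\mathsf E}
\newcommand{\La}{\Lambda}
\newcommand{\ff}{\mathrm f}

\begin{document}

\begin{center}
{\Large Convergence to Non-Equilibrium Stationary States\\[1mm]
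in Strongly Pinned Quantum Oscillator Chains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study a chain of quantum oscillators with harmonic coupling and polynomial pinning of degree at least four, such as the $\phi^4$ chain. Its ends interact with two Bose fields at different temperatures. We prove that every normal initial state converges to the same stationary state. The length of the chain, the temperatures, the anharmonicity and the strength of the coupling are arbitrary, and no Markov approximation is made. The proof rests on an energy barrier of Nekhoroshev type, which the reservoirs can cross only downwards, and on a control argument that takes the place of hypoellipticity.
\end{abstract}

\section{Introduction}

A system placed between two thermal reservoirs is expected to forget its initial condition and settle into a stationary non-equilibrium state (SNS). There is no formula for this state, so even its existence must be extracted from the dynamics. The standard test case is a chain of anharmonic oscillators coupled at its ends to two free fields \cite{EPR1}.

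In classical mechanics, Rey-Bellet and Thomas \cite{RT} proved convergence to a unique SNS when the interaction between neighbors grows at least as fast as the pinning potential. They pointed out that in the opposite case even existence is an open problem. The oscillators then decouple at high energy, and energy is trapped in breathers. This restriction excludes the simplest anharmonic crystal, the $\phi^4$ chain. A second restriction is that the theory is classical; the known quantum results are perturbative. Here we treat the strongly pinned quantum chain, of any length and with no small parameter.

We set $\hbar=1$. The Hamiltonian is $H_B+H_S+H_I$. Here $H_B$ is the energy of two free massless Bose fields, labeled by $b\in\{1,n\}$ with $n\ge2$, and
\[
H_S=\sum_{i=1}^n\Big(\frac{p_i^2}2+U_i(q_i)\Big)+\sum_{i=1}^{n-1}\frac{\kappa_i}2(q_i-q_{i+1})^2,
\qquad H_I=q_1\Phi_1+q_n\Phi_n .
\]
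The chain Hamiltonian acts on $\fh=L^2(\R^n)$, and the force $\Phi_b$ is linear in the field $b$. In equilibrium at inverse temperature $\beta_b\in(0,\infty)$, the free force is Gaussian with
\begin{equation}\label{cov}
\langle\Phi_b(t)\Phi_b(s)\rangle=\int_\R S_b(\omega)e^{-i\omega(t-s)}\frac{d\omega}{2\pi},
\qquad S_b(\omega)=\frac{J_b(\omega)}{1-e^{-\beta_b\omega}},
\end{equation}
where $J_b$ is the spectral density. We assume the following.

\begin{itemize}
\item {\bf H1 Strong pinning}: The $U_i$ are real polynomials of the same even degree $k\ge4$ with positive leading coefficients, and $\kappa_i>0$.
\item {\bf H2 Rational coupling}: $J_b(\omega)=\omega/Q_b(\omega^2)$, where $Q_b$ is a real polynomial of degree at least $2$ which is positive on $[0,\infty)$.
\end{itemize}

Condition {\bf H2} is the rationality assumption of \cite{EPR1,RT}. The lower bound on the degree makes the variance of the quantum force finite. The $U_i$ may have several wells, and a quadratic counterterm can be included in $U_1$ and $U_n$.

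\begin{theorem}\label{main1}
Under {\bf H1} and {\bf H2} there is a density matrix $\rho_+$ on $\fh$ with the following property. If the reservoirs start in equilibrium at inverse temperatures $\beta_1,\beta_n$ and the chain starts in an arbitrary state, then the reduced density matrix $\rho(t)$ of the chain satisfies
\[
\lim_{t\to\infty}\|\rho(t)-\rho_+\|_1=0 .
\]
\end{theorem}

Theorem \ref{main} below also covers correlated initial states and observables of the reservoirs.

For classical chains with dominant interaction, existence and uniqueness of the SNS are treated in \cite{EPR1,EPR2,EH,RT,Ca,CEHR}. With dominant pinning, Hairer and Mattingly \cite{HM2} proved existence for three oscillators and showed that longer chains can have no spectral gap. Chains of three and four rotors are treated in \cite{CEP,CE}, and damped chains without noise in \cite{DLS}. The recent review \cite{GLM} lists the strongly pinned problem as open.

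In quantum mechanics, relaxation is known for small systems weakly coupled to one reservoir \cite{JP1,BFS} or to several \cite{JP2,MMS,DK}; see the survey \cite{DJP}. For oscillators it is known when the anharmonic part of the potential is small and bounded \cite{Ma,Sp,FL,Ko,MB}. None of these results allows a quartic potential.

Let us describe the proof. The main task is to show that energy does not accumulate in the chain. At energy $\La$ the fastest oscillators have frequency $\nu=\La^{1/2-1/k}$. A breather in the bulk radiates at a rate which is a high negative power of $\La$. This has to be compared with heating by the reservoirs, in the presence of all the resonances between several breathers.

A quantum reservoir can absorb energy at any frequency, but it supplies energy essentially only in quanta much smaller than $\nu$. We show that small quanta cannot be accumulated. Because the energy is a convex function of the quantum numbers, it is close to a function $F$ which no such process can increase. The construction of $F$ is a one-sided version of Nekhoroshev's geometric argument \cite{Ne}; related constructions for chains and for quantum systems appear in \cite{DH,BL}. Adiabatic switching of the couplings, in the spirit of \cite{BS}, turns $F$ into a barrier for the true dynamics during any polynomially long time. Every emitted quantum of high frequency lowers $F$, and a breather must emit such quanta. Hence the energy falls.

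Uniqueness needs a substitute for the Markov property. Unitarity shows that radiation which has traveled far has little effect on the entire future. This plays the role of the asymptotic strong Feller property of \cite{HM1}. We combine it with a maximum principle and with the fact that a thermal field can imitate any external force.

We obtain no rate of convergence, and we do not study the heat current. The proof uses $\hbar>0$ and does not settle the classical problem.

Sec.~\ref{sec:eq} sets up the dynamics and states the precise result. Sec.~\ref{sec:bar} constructs the barrier and proves recurrence. Sec.~\ref{sec:acc} deals with locality and accessibility, and Sec.~\ref{sec:proof} concludes the proof.

\section{Effective Equations}\label{sec:eq}

We use the Araki--Woods representation \cite{AW} in the form of \cite{JP1}. Let $\fk=L^2(\R,dx)\oplus L^2(\R,dx)$, with one summand for each reservoir. Let $\cF$ be the Fock space over $\fk$, with vacuum $\Omega$. We put
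\[
\Phi(f)=a(f)+a^*(f),\qquad W(f)=e^{i\Phi(f)},\qquad \omega=-i\partial_x,\qquad \cL_0=d\Gamma(\omega),
\]
and $f_t=e^{it\omega}f=f(\cdot+t)$. Let $g_b$ be the function in the $b$-th summand with Fourier transform $\hat g_b=\sqrt{S_b}$. In the state $\Omega$, the fields $\Phi(g_{b,t})$ have the covariance \eqref{cov}. Thus $\Omega$ represents the two equilibrium states, and the dynamics on $\fh\otimes\cF$ is generated by $H_S+\cL_0+\sum_bq_b\Phi(g_b)$. The quanta move to the right with unit speed and meet the chain near $x=0$.

By {\bf H2}, $\hat g_b$ is analytic in a strip, where it is a symbol of order $-3/2$. Hence we can fix $\theta>0$ so small that
\begin{equation}\label{gdecay}
|g_b(x)|+|x|^{1/2}|g_b'(x)|\le Ce^{-3\theta|x|},
\end{equation}
and that $S_b(\omega)+S_b(-\omega)$ has no zero or pole for $|{\rm Im}\,\omega|\le4\theta$. We add a constant to $H_S$ so that $H_S\ge1$, and define
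\[
G=H_S+d\Gamma(e^{-2\theta x}),\qquad \cD=D(G^{1/2}),\qquad \cT=\{f\in\fk: e^{\theta|x|}f\in\fk\}.
\]
Note that $\|a(f)\psi\|\le\|e^{\theta x}f\|\,\|G^{1/2}\psi\|$.

We shall also apply external forces. Let $\cC$ be the space of controls $v:[0,\infty)\to\R^2$ with $\|v\|_\cC=\int(1+t)|v(t)|dt<\infty$. In the interaction picture the Hamiltonian is
\[
H^v(t)=H_S+\sum_bq_b\big(\Phi(g_{b,t})+v_b(t)\big).
\]
For $f\in\cT$ we define $v_f\in\cC$ by $v_{f,b}(t)=2\,{\rm Im}\langle f,g_{b,t}\rangle$.

\begin{lemma}\label{dyn}
$H^v(t)$ generates a unique unitary propagator $U^v(t,s)$ preserving $\cD$. Write $U^v(t)=U^v(t,0)$. For $f\in\cT$, $\psi\in\cD$ and $t\ge0$,
\begin{align}
U^v(t)W(f)&=W(f)U^{v+v_f}(t),\label{shift}\\
[a(f),U^v(t)]\psi&=-i\sum_b\int_0^t\langle f,g_{b,s}\rangle\,U^v(t,s)q_bU^v(s)\psi\,ds,\label{pull}\\
\|q_bU^v(t)\psi\|&\le C(1+t)\|G^{1/2}\psi\|,\label{apriori}
\end{align}
where $C$ depends on $v$ only through $\|v\|_\cC$.
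\end{lemma}

\begin{proof}
The forms $H^v(t)$ and $i[H^v(t),G]$ are bounded by $c(t)G$, with $c$ locally integrable. The bounded generators $(1+\epsilon G)^{-1}H^v(t)(1+\epsilon G)^{-1}$ satisfy the same bounds. Their propagators are therefore bounded on $\cD$ uniformly in $\epsilon$, and weak limits solve the equation. The scalar product of two solutions is constant, which gives uniqueness and unitarity. Uniqueness implies \eqref{shift}, and differentiation in $f$ gives \eqref{pull}.

Let $\|\psi\|=1$, $\psi_t=U^v(t)\psi$ and $e(t)=\sup_{s\le t}\|H_S^{1/2}\psi_s\|$. We have
\[
\frac d{dt}\langle\psi_t,H_S\psi_t\rangle=-\sum_b{\rm Re}\,\big\langle p_b\psi_t,(2a(g_{b,t})+v_b(t))\psi_t\big\rangle .
\]
Since $k\ge4$, $\|q_b\psi_t\|\le Ce(t)^{1/2}$. By \eqref{pull}, $\|a(g_{b,t})\psi_t\|\le Ce^{-\theta t}\|G^{1/2}\psi\|+Ce(t)^{1/2}$. Hence $e(t)\le C\|G^{1/2}\psi\|+Cte(t)^{1/2}$, and \eqref{apriori} follows.
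\end{proof}

The same construction works with the total number operator in place of $d\Gamma(e^{-2\theta x})$. We may thus also use Duhamel's formula on vectors of finite energy and finite mean particle number.

Put $\bU^v(t)=e^{-it\cL_0}U^v(t)$ and $\tau^v_t(Y)=\bU^v(t)^*Y\bU^v(t)$. We drop the index when $v=0$; then $\bU(t)$ extends to a unitary group. Let $\cF_R$ be the Fock space of the modes in $x<R$, and let $\cA_R$ be the algebra of all bounded operators on $\fh\otimes\cF_R$. A normal state is a density matrix on $\fh\otimes\cF$.

\begin{theorem}\label{main}
Assume {\bf H1} and {\bf H2}. There is a state $\omega_+$ on $\bigcup_R\cA_R$, normal on each $\cA_R$, such that for every normal state $\phi$ and every $R$
\begin{equation}\label{conv}
\lim_{t\to\infty}\ \sup_{Y\in\cA_R,\ \|Y\|\le1}|\phi(\tau_t(Y))-\omega_+(Y)|=0 .
\end{equation}
Moreover, for bounded $A$ on $\fh$ and $f\in\cT$, the expectation $\phi(\tau_t(A\otimes W(f)))$ has a limit which does not depend on $\phi$.
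\end{theorem}

In particular there is exactly one natural non-equilibrium state in the sense of Ruelle \cite{Ru}, and no time average is needed to reach it. Theorem \ref{main1} is the special case $Y=A\otimes1$. The proof has three ingredients.

\begin{itemize}
\item {\bf Recurrence}: at large times the state is close to a fixed, locally compact set (Theorem \ref{recur}). This is the main technical result.
\item {\bf Locality}: the whole future depends continuously on the restrictions of the state to the algebras $\cA_R$ (Lemma \ref{local}).
\item {\bf Accessibility}: external forces, and hence the reservoirs, can steer the chain in all directions (Propositions \ref{extreme} and \ref{irred}).
\end{itemize}

\section{Energy Barrier and Recurrence}\label{sec:bar}

Throughout this section $\La$ is a large energy. A quantity is \emph{negligible} if it is $O(\La^{-r})$ for every $r$, and $\approx$ denotes equality up to a vector of negligible norm. Constants never depend on $\La$ or on the initial vector.

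\subsection{Scaling and Truncated Dynamics}

Write $H_S=H_0+V_1(q)$, where $H_0=\sum_iH_i$ and $H_i=p_i^2/2+\lambda_iq_i^k$. Then $V_1$ is a sum of one-site polynomials of degree less than $k$ and of the terms $-\kappa_iq_iq_{i+1}$. By the Bohr--Sommerfeld rule \cite{Ti,HR}, the eigenvalues of $H_i$ are
\begin{equation}\label{BSrule}
e_i(m)=c_i(m+\tfrac12)^\mu+O(1),\qquad \mu=\frac{2k}{k+2}\in(1,2).
\end{equation}
The $r$-fold commutator of $H_i$ with $q_i$ is a polynomial in $(q_i,p_i)$. On the subspace $H_i\le E$ its norm is $O(E^{1/k+r(1/2-1/k)})$. Together with \eqref{BSrule} this gives, in the eigenbasis of $H_i$,
\begin{equation}\label{band}
|\langle m'|q_i|m\rangle|\le C_r(1+m+m')(1+|m-m'|)^{-r}.
\end{equation}
From now on $m\in\mathbb N^n$ labels the eigenvectors of $H_0$, and $\cE(m)=\sum_ie_i(m_i)$. The frequency and the effective Planck constant at energy $\La$ are
\[
\nu=\La^{1/2-1/k},\qquad h=\nu/\La .
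\]

Fix a smooth function $0\le\zeta\le1$, equal to $1$ on $[0,5]$ and to $0$ on $[6,\infty)$. Put
\[
y_i(t)=e^{itH_0}\zeta(H_i/\La)\,q_i\,\zeta(H_i/\La)e^{-itH_0},
\]
so that $\|y_i(t)\|\le A\La^{1/k}$ for some constant $A$. The \emph{truncated dynamics} is $\hat\bU(t)=e^{-it(H_0+\cL_0)}\cS(t,0)$, where $\cS$ is the propagator generated by
\[
I(t)=V_1(y(t))+\sum_by_b(t)\Phi(g_{b,t}).
\]
It preserves the conditions $H_i\le6\La$. It satisfies the analog of \eqref{pull}, with the bounded source $y_b$ in place of $q_b$.

A vector $\psi$ is called \emph{$\La$-admissible} if $\one(H_0>\La)\psi=0$, if all moments of its particle number are finite, and if for all $r\ge0$ and $f_1,\dots,f_r\in\fk$
\begin{equation}\label{source}
\|a(f_1)\cdots a(f_r)\psi\|\le\prod_{i=1}^r\sum_b\int_{-\infty}^0 2A\max(\La,|s|)^{1/k}\,|\langle f_i,g_{b,s}\rangle|\,ds .
\end{equation}
The case $r=0$ says that $\|\psi\|\le1$. In words, the field looks as if it had been radiated in the past by a source of bounded size.

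\begin{theorem}\label{step}
There are $K\ge2$ and $c>0$ such that for large $\La$, for $T=\La^K$, and for every $\La$-admissible $\psi$,
\begin{gather}
\sup_{0\le t\le T}\|(\bU(t)-\hat\bU(t))\psi\|\le\La^{-c},\label{step1}\\
\frac1T\int_0^T\|\one(H_0>\La/2)\hat\bU(t)\psi\|^2dt\le\La^{-c}.\label{step2}
\end{gather}
\end{theorem}

The proof uses a small parameter $\delta>0$ and the scales
\begin{gather*}
\varrho=\La^{-10^{-n}\delta/2},\qquad L=\varrho^{-1/(10n)},\qquad t_0=\La^{2\delta}/\nu,\\
\nu_0=\nu\La^{-\delta},\qquad\nu_1=\nu\La^{-\delta/2},\qquad\nu_2=\nu\varrho^{1/8}.
\end{gather*}
Thus $1/t_0\ll\nu_0\ll\nu_1\ll\nu_2\ll\nu$, each ratio being a power of $\La$. In expressions such as $\La^{C\delta}$, the constant $C$ depends only on $n$ and $k$.

\subsection{A Barrier on the Lattice of Quantum Numbers}

\begin{lemma}\label{lattice}
There is a function $F$ on $\mathbb N^n$ with $|F-\cE|\le2\varrho\La$ such that, whenever $\cE(m)\le3\La$ and $|m'-m|\le L$,
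\begin{align*}
\cE(m')-\cE(m)\le\nu_1\quad&\Longrightarrow\quad F(m')\le F(m),\\
\cE(m')-\cE(m)\le-\nu_2/2\quad&\Longrightarrow\quad F(m')\le F(m)-\nu_2/4 .
\end{align*}
\end{lemma}

\begin{proof}
Let $\sE(x)=\sum_ic_i|x_i|^\mu$ and $x_i=h(m_i+\frac12)$. Then $\cE(m)=\La\sE(x)+O(1)$. Consider the subspaces $\cR\subset\R^n$, including $\{0\}$, which are spanned by integer vectors of length at most $L$. Define
\[
\sE_\cR(x)=\min_{x+\cR}\sE,\qquad \varrho_d=\varrho^{10^{n-d}},\qquad F(m)=\La\max_\cR\big(\sE_\cR(x)+\varrho_{\dim\cR}\big).
\]
The bound on $F-\cE$ is clear. Note that $\varrho_0=\nu_1/\nu$.

Let $x'$ correspond to $m'=m+l$. Choose $\cR$, of dimension $d$, which realizes the maximum at $x'$. Let $x^*$ minimize $\sE$ on $x'+\cR$, and put $w=\nabla\sE(x^*)$, so that $w\perp\cR$. By convexity,
\begin{equation}\label{dF}
F(m')-F(m)\le\La\big(\sE_\cR(x')-\sE_\cR(x)\big)\le\nu\,w\cdot l .
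\end{equation}
Comparison with the subspace $\{0\}$ gives $\sE(x')-\sE(x^*)\le\varrho_d$. Since $\nabla\sE$ is H\"older continuous of order $\mu-1$, the left side is at least $c|\nabla\sE(x')-w|^{\mu/(\mu-1)}$. As $\mu/(\mu-1)\le4$ and $\delta$ is small, we obtain
\begin{equation}\label{dE}
\cE(m')-\cE(m)=\nu\nabla\sE(x')\cdot l+O(L^2)=\nu\,w\cdot l+O(\nu L\varrho_d^{1/4}).
\end{equation}

If $l\in\cR$, then $w\cdot l=0$. Hence $F(m')\le F(m)$ and $|\cE(m')-\cE(m)|\ll\nu_2$, and both implications hold.

If $l\notin\cR$, compare $\cR$ with $\cR'=\cR+\R l$. This gives $\sE_\cR(x')-\sE_{\cR'}(x')\ge\varrho_{d+1}/2$. The minimizer on $x'+\cR'$ has the form $x^*+tl+z$ with $z\in\cR$. Both minimizers are bounded. Moreover ${\rm dist}(l,\cR)\ge L^{-n}$, because the Gram determinant of independent integer vectors is at least $1$. So $|t|\le CL^n$, and convexity yields
\[
|w\cdot l|\ge c\varrho_{d+1}L^{-n}\gg L\varrho_d^{1/4}+\varrho_0 .
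\]
By \eqref{dE}, the energy difference equals $(1+o(1))\nu\,w\cdot l$ and exceeds $\nu_1$ in absolute value. If it is at most $\nu_1$, it is therefore negative. In that case \eqref{dF} gives $F(m')-F(m)\le\frac12(\cE(m')-\cE(m))$.
\end{proof}

\subsection{Short-Time Expansions}

We first split the reservoirs according to frequency. Choose smooth functions $\vartheta_0,\vartheta_1,\vartheta_2$ with $\sum\vartheta_i^2=1$ and $|\vartheta_i^{(r)}(\omega)|\le C_r(\nu_0+|\omega|)^{-r}$, supported respectively in $(-\infty,2\nu_0]$, $[\nu_0,2\nu_2]$ and $[\nu_2,\infty)$. The map $f\mapsto\bigoplus_i\vartheta_i(\omega)f$ embeds $\fk$ isometrically in $\fk^3$. We put the additional modes in the vacuum, which changes nothing. Now $g_b=g_b^0+g_b^1+g_b^2$, with terms in orthogonal subspaces.

Quanta in the first subspace are called \emph{slow}, the others \emph{fast}, and those in the third subspace \emph{hard}. Put
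\[
g_b^\ff=g_b^1+g_b^2,\qquad I^\ff(t)=\sum_by_b(t)\Phi(g^\ff_{b,t}),\qquad I^0=I-I^\ff .
\]
The function $S_b$ is a symbol of order $-3$ and decays exponentially as $\omega\to-\infty$. Hence $\|\partial_t^jg^0_{b,t}\|\le C_j\nu_0^j$, and
\begin{equation}\label{corr}
\begin{aligned}
|\langle\partial_t^jg^0_{b,t},g^0_{b,s}\rangle|&\le C_{j,r}\,\nu_0^j(1+|t-s|)^{-r},\\
|\langle g^\ff_{b,t},g^\ff_{b,s}\rangle|&\le C_r\,\nu_0^{-2}(1+\nu_0|t-s|)^{-r}.
\end{aligned}
\end{equation}
The second bound also holds for $g^1_b$ and $g^2_b$ separately.

A \emph{switching function} is a smooth $\chi:\R\to[0,1]$ with $|\chi^{(r)}|\le C_rt_0^{-r}$. We write $\cS_\chi$ for the propagator of $I^0+\chi I^\ff$. A vector is \emph{tame} if it is obtained from a $\La$-admissible vector by a bounded number of the following operations:
\begin{itemize}
\item propagators of $\tilde\chi I^0+\chi I^\ff$ over a subinterval of $[-1,2T]$, or their inverses, where $\tilde\chi$ and $\chi$ are switching functions;
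\item contractions acting on the chain;
\item projections which depend only on $m$ and on the number of hard quanta.
\end{itemize}
It is \emph{clean at time $s\ge t_0$} if $I^\ff$ is used in these operations only before time $s-t_0$.

\begin{lemma}\label{wick}
Insert a bounded number of field operators, at times $t\ge-1$, anywhere among the operations which define a tame vector. The norm of the result is at most a constant times the product of a factor $\La^{1/k}\nu_0^j$ for each $\Phi(\partial_t^jg^0_{b,t})$ and a factor $\nu_0^{-1}$ for each $\Phi(g^\ff_{b,t})$. If $\xi$ is clean at $s$, then $a(g^\ff_{b,t})\xi\approx0$ for $t\ge s$.
\end{lemma}

\begin{proof}
In the squared norm, move all annihilation operators to the right and all creation operators to the left. Passing a projection only replaces it by another projection. So each $a(f)$ ends in one of three ways. It is contracted with some $a^*(f')$; or it is replaced, by \eqref{pull}, by a source $y_b(u)$ integrated against a correlation \eqref{corr}; or it reaches the admissible vector, where \eqref{source} applies. The bounds follow from \eqref{corr} and $\La^{1/k}\le\nu_0^2$. The last claim follows in the same way, since $\nu_0t_0=\La^\delta$.
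\end{proof}

To \emph{insert a gap} at time $u$ is to multiply $\chi$ by a switching function which vanishes on $[u-t_0,u+t_0]$ and equals $1$ outside $[u-2t_0,u+2t_0]$. Write the propagator over the latter interval as
\begin{equation}\label{gap}
(\text{propagator with the gap})+\Delta_u .
\end{equation}
By Duhamel's formula and Lemma \ref{wick}, a product of propagators containing $r$ factors $\Delta_u$ sends a tame vector to a vector of norm $O(\gamma^r)$. Here
\[
\gamma=t_0\La^{1/k}/\nu_0\le\La^{-1/5}.
\]

The coupling $I^0$ is not small in norm, but its commutators are. Call \emph{vertices} the monomials of which $I(t)$ is made. These are the powers $y_i^d$ with $d<k$, the \emph{bonds} $y_iy_{i+1}$, and the products of $y_b$ with a slow or a fast field.

\begin{lemma}\label{comm}
Let $X$ be $\La^{-1/k}y_i(t)$ or $\La^{-1}$ times a vertex. Take its iterated commutator with $r$ vertices, $r_0$ of which are bonds, all times lying in an interval of length $O(t_0)$. The result is a sum of boundedly many terms $B\prod(\La^{-1/2}\Phi)$, where $B$ acts on the chain and
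\[
\|B\|\le C_r\,t_0^{-r}\La^{C\delta r}\,\nu^{-2r_0}\La^{-(r-r_0)/k}.
\]
The same holds, with $\delta+\alpha$ in place of $\delta$, if $X$ is a smooth step function of $(H_i-E)/\La^{1-\alpha}$, where $0\le i\le n$, $E=O(\La)$ and $\alpha>0$ is small.
\end{lemma}

\begin{proof}
After rescaling $q$ by $\La^{1/k}$, the operator $H_i/\La$ is the $h$-quantization of $p^2/2+\lambda_iq^k$. On bounded sets the flow $\phi_t$ of this Hamiltonian satisfies
\[
|\partial^j\phi_t|\le C_j(1+|t|)^{3j}.
\]
Indeed, at a point of energy $E$, rescale by $E'=\max(E,(1+|t|)^{-2k/(k-2)})$. One obtains either the flow near energy $1$, where action-angle variables give the bound $C_j(1+|t|)^j$, or the flow for a time at most $1$ on a compact set. The rescaling costs at most $(1+|t|)^2$ for each derivative.

The rescaled time $\nu t$ is $O(\La^{2\delta})$. The semiclassical functional calculus and Egorov's expansion \cite{DS,BR} therefore show that $\La^{-1/k}y_i(t)$ is, up to a negligible error, the quantization of a symbol whose derivatives of order $j$ are $O(\La^{C\delta j})$. In this class each commutator gains $h\La^{C\delta}$. For the step functions the same is true with $\delta+\alpha$. The commutator of two fields $\La^{-1/2}\Phi$ is a number of size $O(1/\La)\le h$.

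With these normalizations a bond has size $\La^{2/k}=\La\nu^{-2}$, and every other vertex has size at most $\La^{1-1/k}$. Since $h\La=\La^{2\delta}/t_0$, the claim follows.
\end{proof}

Let $\cV$ be the propagator of $\tilde I=\tilde\chi I^0+\chi I^\ff$ over an interval $[s,t]$ of length $O(t_0)$. For small $\delta$ and $\alpha$, Lemmas \ref{wick} and \ref{comm} give
\begin{equation}\label{exp}
\cV^*X\cV=\sum_{j<r}i^j\!\!\int\limits_{s<u_j<\dots<u_1<t}\!\![\tilde I(u_j),\dots,[\tilde I(u_1),X]\dots]\,du+O(\La^{-r/(2k)}).
\end{equation}
This holds on tame vectors, also with fields inserted. Apply it to a step function, and use \eqref{band} on each term of the sum. We find that on tame vectors, up to a negligible error,
\begin{equation}\label{move}
\cV\text{ and }\cV^*\text{ change each of }H_0,H_1,\dots,H_n\text{ by at most }\La^{1-\alpha}.
\end{equation}

Now fix a $\La$-admissible $\psi$. Insert a gap at time $2t_0$ in its evolution, and call the result $\psi^{\rm g}_t$. Then
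\begin{equation}\label{close}
\|\psi^{\rm g}_t-\cS(t,0)\psi\|=O(\gamma).
\end{equation}
The \emph{reference evolution} $\psi_t$ is defined in the same way, except that after time $2t_0$ the coupling $I^\ff$ acts on a new copy of the fast modes, initially in the vacuum.

For $t\le2T$, a contraction $B$ of the chain has the same expectation in $\psi^{\rm g}_t$ and in $\psi_t$, up to a negligible error. To see this, use after the gap the coupling function $g^\phi=\cos\phi\,g^{\ff,\rm old}+\sin\phi\,g^{\ff,\rm new}$. The derivative in $\phi$ of the expectation of $B$ has the form
\[
\sum_b\int\big\langle\psi_{2t_0},B_{b,u}\,\Phi(\partial_\phi g^\phi_{b,u})\psi_{2t_0}\big\rangle\,du,\qquad\|B_{b,u}\|\le C\La^{1/k}.
\]
Since $\partial_\phi g^\phi_{b,u}$ is orthogonal to all coupling functions used after the gap, $a(\partial_\phi g^\phi_{b,u})$ commutes with $B_{b,u}$. Its action on $\psi_{2t_0}$ is negligible by Lemma \ref{wick}.

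From now on, tame vectors are built from $\psi_{2t_0}$, and ``fast'', ``hard'' and ``clean'' refer to the new copy. The preceding lemmas are unaffected. The number of fast quanta now has all its moments bounded by powers of $\La$, since they are created from the vacuum by a bounded source during a time $O(T)$. Let $N$ be the number of hard quanta.

A \emph{word} is an operator
\[
\int w(s_1,\dots,s_r)X_1(s_1)\cdots X_r(s_r)\,ds,
\]
where each $X_j$ is a vertex or a $y_i$, the kernel $w$ is supported in a cube of side $O(t_0)$, and
\[
|(\partial_1+\dots+\partial_r)^jw|\le C_j\La^Ct_0^{-j}\quad\text{for all }j .
\]
Only simultaneous translations are constrained. So $w$ may contain time-ordering step functions as well as switching functions.

\begin{lemma}[Selection rule]\label{select}
Consider a word whose kernel is multiplied by $e^{i\omega s_a}$, for one of the times $s_a$ and some $\omega\ge0$. Let $\xi$ be tame, with $H_0\le6n\La$, and clean at all times at which fast fields occur in the word. Up to a negligible error, the word produces in $\xi$ only transitions $(m,N)\to(m',N+j)$ with
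\[
j\ge0,\qquad|m'-m|\le L,\qquad\cE(m')-\cE(m)\le\nu_1-\omega-j\nu_2 .
\]
\end{lemma}

\begin{proof}
Transitions with $|m'-m|>L$ are negligible by \eqref{band}. Put the fast fields in Wick order. The contractions are bounded functions of time differences and can be absorbed in $w$. Terms containing a fast annihilation operator are negligible by Lemma \ref{wick}.

Consider a remaining term and a pair $m,m'$. The term creates fast quanta of frequencies $\omega_1,\dots,\omega_p>0$, of which $j$ are hard. Translate all times by $u$. Apart from its effect on $w$ and on the slow fields, this multiplies the integrand by $e^{iu\Theta}$, where
\[
\Theta=\omega+\cE(m')-\cE(m)+\omega_1+\dots+\omega_p .
\]
If the last inequality of the lemma fails, then $\Theta>\nu_1$. An integration by parts in $u$ multiplies the wave function of the created quanta by $1/\Theta$. It puts a derivative on $w$ or on a slow field, which costs $O(\nu_0)$. Each such step gains $\nu_0/\nu_1=\La^{-\delta/2}$. All other factors, including the size of the creation operators and the number of pairs $(m,m')$, are bounded by a fixed power of $\La$.
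\end{proof}

\subsection{The Barrier Holds for Long Times}

Let $\chi_*$ be a switching function equal to $0$ on $(-\infty,-t_0]$ and to $1$ on $[0,\infty)$. Let $\cU_t(u)$ be the propagator of $\chi_*(\cdot-t)I^0$ from time $t-t_0$ to time $u$, and put $\cU_t=\cU_t(t)$. This unitary switches on the coupling $I^0$ adiabatically. We define
\[
\tilde\cS_\chi(t,s)=\cU_t^*\cS_\chi(t,s)\cU_s,\qquad P=\one(F(m)+N\le2\La),\qquad P^\perp=1-P .
\]

\begin{prop}\label{barrier}
Let $\chi$ be a switching function supported in $[s,t]\subset[2t_0,2T]$. Let $\xi$ be tame and clean at $s$. Then $\|P^\perp\tilde\cS_\chi(t,s)\xi\|\le\|P^\perp\xi\|$, up to a negligible error.
\end{prop}

\begin{proof}
The operator $\tilde\cS_\chi$ is unitary, and $P\xi$ is tame and clean. So we may assume $\xi=P\xi$. Lemmas \ref{lattice} and \ref{select} show that a word $\mathcal O$ satisfies
\begin{equation}\label{tri}
P^\perp\mathcal OP\xi'\approx0
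\end{equation}
for every tame $\xi'$ which is clean as required in Lemma \ref{select}. Indeed, an allowed transition with $j=0$ does not increase $F$. One with $j\ge1$ lowers $F$ by $\nu_2/4\ge j$.

\emph{Step 1: $\chi=0$.} Differentiating $\cU_t$ shows that $\tilde\cS_0$ is generated by
\[
Z(t)=\int\chi_*'(u-t)\,\cU_t(u)^*I^0(u)\,\cU_t(u)\,du .
\]
By \eqref{exp}, $Z(t)$ is a finite sum of words without fast fields, up to an error of any prescribed order. For $\xi_t=\tilde\cS_0(t,s)\xi$, the derivative of $\|P^\perp\xi_t\|$ is bounded by $\|P^\perp Z(t)P\xi_t\|$. This is negligible by \eqref{tri}.

\emph{Step 2: $t-s=O(t_0)$.} Write $\tilde\cS_\chi=\tilde\cS_0\cV$. Then $\cV$ is the propagator of
\[
\chi(u)\sum_b\cU_s(u)^*y_b(u)\,\cU_s(u)\,\Phi(g^\ff_{b,u}).
\]
Expand $\cV$ in its Dyson series. The remainder of order $r$ is $O(\gamma^r)$ by Lemma \ref{wick}. Then expand each $\cU_s(u)^*y_b(u)\cU_s(u)$ by \eqref{exp}. All times are confined to an interval of length $O(t_0)$ by time ordering and by the switching functions. Hence $\cV\xi$ equals $\xi$ plus a finite sum of words applied to $\xi$, up to an error of any prescribed order. So $P^\perp\cV\xi\approx0$, and Step 1 applies to $P\cV\xi$.

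\emph{Step 3: induction on the length.} Suppose that the proposition holds for all intervals of length $O(\ell)$, where $\ell\ge t_0$. Let $t-s=O(\ell\La^{1/10})$. Mark times in $[s,t]$ with spacing $10\ell$. Apply \eqref{gap} at these times one after the other, and stop expanding a term as soon as it contains $r$ factors $\Delta_u$. The stopped terms have total norm $O((\La^{1/10}\gamma)^r)=O(\La^{-r/10})$.

The other terms are polynomially many. Each is a signed sum of at most $2^r$ propagators in which successive gaps are at most $10r\ell$ apart. Cut such a propagator at the centers of its gaps. The vector is clean at each cut, so the induction hypothesis applies to every piece. These terms therefore have a negligible component in the range of $P^\perp$. Since $r$ is arbitrary, the proposition holds for the longer interval. A bounded number of steps reaches the length $2T$.
\end{proof}

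By \eqref{move}, the vector $\cU_{2t_0}^*\psi_{2t_0}$ lies in the range of $P$, up to a negligible error. Given $t\le T+1$, switch off $I^\ff$ during $[t,t+t_0]$. Proposition \ref{barrier} and \eqref{move} give
\begin{equation}\label{top}
\one(H_0>3\La)\psi_t\approx0 .
\end{equation}
The same then holds for $\psi^{\rm g}_t$. By \eqref{band}, the truncation has a negligible effect on such vectors. So after the gap, $\psi^{\rm g}_t$ solves the untruncated equation up to a negligible error. Until the end of the gap, $\cS(t,0)\psi$ does so by \eqref{move}. Duhamel's formula and \eqref{close} now prove \eqref{step1}.

Next let $\chi$ be the switching function of the reference evolution, switched off after time $T+1$. By Proposition \ref{barrier}, the final expectation of $N$ is at most $3\La$. We compute this expectation with \eqref{pull}, using that the hard modes start in the vacuum. With $Y(t)=\cS_\chi(t,2t_0)^*y_1(t)\cS_\chi(t,2t_0)\psi_{2t_0}$, we get
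\begin{equation}\label{budget}
\int_{2\nu_2}^\infty S_1(\omega)\Big\|\int_{2t_0}^\infty e^{i\omega t}\chi(t)Y(t)\,dt\Big\|^2d\omega\le C\La .
\end{equation}
The right side does not grow with $T$. Thus the chain emits very little at high frequency.

\subsection{Emission and Proof of Theorem \ref{step}}

We now show that a fast oscillator must radiate through the slower ones on its left. We fix $K$ large, depending only on $n$ and on the degree of $Q_1$.

\begin{prop}\label{emit}
Let $1\le j\le n$, let $\alpha>0$ be small, and put $\Pi=\prod_{i=1}^{j-1}\one(H_i\le\La^{1-\alpha})$. If $\delta$ is small enough in terms of $\alpha$, then
\[
\frac1T\int_1^T\langle\Pi\psi_u,H_j\Pi\psi_u\rangle\,du\le C\La\varrho^{1/4}.
\]
\end{prop}

\begin{proof}
Let $\varphi(t)=\varphi_0((t-u)/t_0)$, where $\varphi_0\in C_c^\infty(0,1)$ is real and not zero. Define
\begin{gather*}
D_\omega=\int e^{i\omega t}\varphi(t)y_j(t)\,dt,\qquad f(t)=\partial_t^{2j-2}\big(e^{i\omega t}\varphi(t)\big),\\
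E_\omega=\int f(t)\,\cS(t,u)^*y_1(t)\cS(t,u)\,dt .
\end{gather*}
Let $\omega\in\mathcal I=[4\nu_2,\nu\La^\delta]$. The Fourier transform of $f$ is concentrated within distance $\nu_2$ of $\omega$, where $S_1$ is bounded below by a fixed negative power of $\La$. Plancherel's theorem and \eqref{budget} therefore give
\begin{equation}\label{Esmall}
\int_1^T\|E_\omega\psi_u\|^2du\le\La^{K_0},
\end{equation}
with $K_0$ depending only on $n$ and on the degree of $Q_1$. We take $K=K_0+10$.

\emph{Step 1: transmission.} Let $\bar\kappa=\kappa_1\cdots\kappa_{j-1}$. We claim that for $\omega\in\mathcal I$
\begin{equation}\label{trans}
\|\Pi(E_\omega-\bar\kappa D_\omega)\psi_u\|\le Ct_0\La^{1/k-\alpha/4}.
\end{equation}
Apply \eqref{gap} at the times $u-10t_0,u-20t_0,\dots$, stopping at the first gap or after $r$ factors $\Delta$. Up to $O(\gamma^r)$, this writes $\psi_u$ as a signed sum of boundedly many vectors $\cV\xi$. Here $\cV=\cS_\chi(u,s)\cU_s$ with $u-s=O(t_0)$, the switching function $\chi$ vanishes before $s$ and equals $1$ on $[u,u+t_0]$, and $\xi$ is tame and clean at $s$. Taking $r$ large, it suffices to prove \eqref{trans} for each $\cV\xi$.

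Let $\Pi'$ be defined like $\Pi$, with $3\La^{1-\alpha}$ in place of $\La^{1-\alpha}$. By \eqref{move} we may replace $\Pi\cV$ by $\Pi\cV\Pi'$. We thus study $\Pi'\cV^*E_\omega\cV\xi$, which we expand by \eqref{exp} to a high order. All couplings are switched on smoothly, so the terms are words with the extra factor $e^{i\omega t}$. There are three kinds of terms.

(i) Some terms involve only sites $i<j$. A transition which ends in the range of $\Pi'$ and has $|m'-m|\le L$ then changes the energy by at most $CL\nu\La^{-\alpha/4}\le\nu_1$. Since $\omega\ge4\nu_2$, these terms are negligible by Lemma \ref{select}.

(ii) Every other nonzero term contains the bonds $(1,2),\dots,(j-1,j)$. Note that $\int|f|\le Ct_0\nu^{2j-2}\La^{C\delta}$. If the term contains a further vertex, Lemma \ref{comm} bounds it by $Ct_0\La^{1/k}\La^{-1/k+C\delta}$.

(iii) The remaining term contains exactly these bonds. With $u_0=t$, its integrand is
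\[
\prod_{i=1}^{j-1}\Big(-i\kappa_i\,\chi_*(u_i-s)\,[y_i(u_i),y_i(u_{i-1})]\Big)\,y_j(u_{j-1}),\qquad u_{j-1}<\dots<u_1<t .
\]
On the range of $\Pi'$ the sites $i<j$ are almost free during a time $O(t_0)$. Indeed, in rescaled variables the second derivative of their potential is $O(\La^{-\alpha/2})$. Since the principal symbol of a commutator is the Poisson bracket, we have on this range
\[
-i[y_i(u_i),y_i(u_{i-1})]=u_{i-1}-u_i+O(t_0\La^{-\alpha/2+C\delta}).
\]
Keep the leading part of each factor and integrate by parts $2j-2$ times in $t$. Since $\chi_*(t-s)=1$ on the support of $\varphi$, the result is exactly $\bar\kappa D_\omega$. The error is $O(t_0\La^{1/k-\alpha/2+C\delta})$.

Finally, $\cV D_\omega\xi=D_\omega\cV\xi+O(t_0\La^{1/k-1/(2k)})$ by \eqref{exp}. This proves \eqref{trans}.

\emph{Step 2: the virial identity.} Put $\eta=\Pi\psi_u$. Under the free evolution,
\[
\frac d{dt}\,\frac{q_jp_j+p_jq_j}2=\Big(1+\frac k2\Big)p_j^2-kH_j .
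\]
Integrate this against $\varphi^2$, and use \eqref{top} to replace $p_j(t)$ by $\dot y_j(t)$. With Plancherel's theorem we get
\[
\langle\eta,H_j\eta\rangle\le\frac C{t_0}\int_\R\omega^2\|D_\omega\eta\|^2d\omega+C\La^{1-2\delta}.
\]
The frequencies $|\omega|\le4\nu_2$ contribute at most $C\nu_2^2\La^{2/k}=C\La\varrho^{1/4}$. The frequencies $|\omega|\ge\nu\La^\delta$ contribute at most $C\La^{1-2\delta}$, because $\|\ddot y_j\|\le C\nu^2\La^{1/k}$.

For $\omega\in\mathcal I$ we have $D_{-\omega}=D_\omega^*$, and the proof of Lemma \ref{comm} gives $\|[D_\omega,D_\omega^*]\|\le Ct_0^2\La^{2/k}h\La^{C\delta}$. So $-\mathcal I$ contributes at most as much as $\mathcal I$, plus $O(h\La^{1+C\delta})$. As $\Pi$ commutes with $D_\omega$, \eqref{trans} bounds the contribution of $\mathcal I$ by
\[
\frac C{t_0}\int_{\mathcal I}\omega^2\|E_\omega\psi_u\|^2d\omega+C\La^{1-\alpha/2+5\delta}.
\]
By \eqref{Esmall}, the mean over $u$ of the first term is at most $1$.
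\end{proof}

\begin{proof}[End of the proof of Theorem \ref{step}]
Choose a small $\alpha_0>0$. For $j=1,\dots,n$, apply Proposition \ref{emit} with $\alpha=\alpha_{j-1}$ and a suitable $\delta$, and define $\alpha_j<\alpha_{j-1}$ by $\La^{-\alpha_j}=\varrho^{1/8}$. By Chebyshev's inequality, the event
\[
H_i\le\La^{1-\alpha_{j-1}}\ \text{ for }1\le i<j,\qquad H_j>\La^{1-\alpha_j}
\]
has time-averaged probability $O(\La^{-\alpha_j})$ in the reference evolution. By \eqref{close}, the same holds in the truncated evolution, which does not depend on $\delta$. If none of these $n$ events occurs, then $H_0\le n\La^{1-\alpha_n}<\La/2$. This proves \eqref{step2}.
\end{proof}

\subsection{Recurrence}

Let $\cK_E$ be the set of vectors $\xi$ with
\[
\|G^{1/2}\xi\|^2+\int e^{-2\theta x}\|\partial_xa(x)\xi\|^2dx\le E .
\]
On $(-\infty,R)$ the form $\int e^{-2\theta x}(|f|^2+|f'|^2)dx$ is strictly positive and has compact resolvent. The sum of its second quantization and $H_S$ therefore has compact resolvent. So the restrictions to $\cA_R$ of the states of the vectors in $\cK_E$ form a precompact set in trace norm.

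\begin{theorem}\label{recur}
For every $\eta>0$ there is $E<\infty$ such that every unit vector $\psi$ satisfies
\[
\limsup_{t\to\infty}{\rm dist}(\bU(t)\psi,\cK_E)\le\eta .
\]
\end{theorem}

\begin{proof}
The vectors $g_{b,s}$ with $s<0$ are total in $\fk$. Indeed, $s\mapsto\langle f,g_{b,s}\rangle$ extends analytically to $0<{\rm Im}\,s<\beta_b/2$. If it vanishes for $s<0$, it vanishes identically, and $\hat g_b>0$.

By density we may thus assume that $\psi$ has finitely many quanta, all in the span of finitely many vectors $\int\varsigma(s)g_{b,s}ds$ with $\varsigma\in C_c(-\infty,0)$. Then $\one(H_0\le\La)\psi$ is $\La$-admissible for all large $\La$.

Suppose that $\xi$ is $\La$-admissible and $s\ge\La$. Then $\one(H_0\le\La/2)\hat\bU(s)\xi$ is $\La/2$-admissible. To see this, commute the annihilation operators through $\hat\bU(s)$. This shifts the source in \eqref{source} by $s$ into the past, and adds a source of size $A\La^{1/k}$ on $[-s,0]$. The result is at most $2A\max(\La/2,|\cdot|)^{1/k}$.

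Given a large $t$, put $\La_0=t^{1/K}$, $\La_i=2^{-i}\La_0$ and $T_i=\La_i^K$. We construct $\La_i$-admissible vectors $\xi_i$ and remaining times $r_i\in[T_i/2,T_i]$, starting from $\xi_0=\one(H_0\le\La_0)\psi$ and $r_0=t$. The times $s$ with $r_i-s\in[T_{i+1}/2,T_{i+1}]$ fill a fixed fraction of $[T_i/4,T_i]$. By Theorem \ref{step}, one of them satisfies
\[
\|\bU(s)\xi_i-\xi_{i+1}\|\le C\La_i^{-c/2},\qquad\text{where }\ \xi_{i+1}=\one(H_0\le\La_{i+1})\hat\bU(s)\xi_i .
\]
We set $r_{i+1}=r_i-s$.

Fix a large $\La_*$ and stop when $\La_i\in[\La_*,2\La_*)$. By \eqref{step1}, $\bU(t)\psi$ is within $\|\psi-\xi_0\|+C\La_*^{-c/2}$ of $\xi=\hat\bU(r_i)\xi_i$. This vector has $H_0\le12n\La_*$. By \eqref{source} and \eqref{pull},
\[
\|a(x)\xi\|+\|\partial_xa(x)\xi\|\le C\La_*\sum_b\int_{-\infty}^0(1+|s|)\big(|g_b|+|g_b'|\big)(x+s)\,ds .
\]
In view of \eqref{gdecay}, $\xi\in\cK_E$ with $E$ depending only on $\La_*$. Finally, $\|\psi-\xi_0\|\to0$ as $t\to\infty$.
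\end{proof}

We call a sequence of unit vectors $\psi_j$ \emph{tight} if for each $\eta>0$ there is $E$ with $\limsup_j{\rm dist}(\psi_j,\cK_E)\le\eta$. A tight sequence has a subsequence whose states converge in trace norm on every $\cA_R$.

\section{Locality and Accessibility}\label{sec:acc}

\begin{lemma}\label{local}
Let $Y\in\cA_{R_0}$ with $\|Y\|\le1$, let $v\in\cC$, and let $R\ge\max(R_0,0)$. For each $t\ge0$ there is $Y'\in\cA_R$ with $\|Y'\|\le1$ and
\[
|\langle\psi,(\tau_t^v(Y)-Y')\psi\rangle|\le Ce^{-\theta R}\|G^{1/2}\psi\|^2,\qquad\psi\in\cD .
\]
The constant does not depend on $t$ or $R$. The same holds for every weak limit point of $\tau^v_t(Y)$.
\end{lemma}

\begin{proof}
Let $U_R^v$ be the propagator obtained by replacing $g_{b,t}$ by $\one_{x<R}\,g_{b,t}$. It belongs to $\cA_R$, so it commutes with $\Phi(\one_{x>R}\,g_{b,t})$. Differentiate the scalar product of the two evolutions and use \eqref{gdecay} and \eqref{apriori}:
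\begin{align*}
\|(U^v(t)-U^v_R(t))\psi\|^2&\le2\sum_b\int_0^t\|q_bU^v(s)\psi\|\,\|\Phi(\one_{x>R}\,g_{b,s})\psi\|\,ds\\
&\le Ce^{-2\theta R}\|G^{1/2}\psi\|^2 .
\end{align*}
Since $Y_t=e^{it\cL_0}Ye^{-it\cL_0}$ lies in $\cA_{R_0-t}$, we can take $Y'=U_R^v(t)^*Y_tU_R^v(t)$. The last claim follows from weak compactness of the unit ball of $\cA_R$.
\end{proof}

Fix a self-adjoint $Y\in\cA_{R_0}$ with $\|Y\|\le1$. Let $\mathcal X$ be the set of weak limit points of $\tau_t(Y)$ as $t\to\infty$. It is weakly compact and invariant under $\tau_s$ for all $s\in\R$. Our aim is to show that it consists of scalars.

By \eqref{apriori}, the strong limit $M(v)=\lim_{t\to\infty}\bU(t)^*\bU^v(t)$ exists and is an isometry. On bounded subsets of $\cC$,
\begin{equation}\label{Mcont}
\|(M(v)-M(v'))\psi\|\le C\|v-v'\|_\cC\|G^{1/2}\psi\| .
\end{equation}
For $X\in\mathcal X$, the operator $M(v)^*XM(v)$ is a weak limit point of $\tau_t^v(Y)$. If $f$ has compact support, then $W(f)$ commutes with $Y_t$ for large $t$. Hence \eqref{shift} gives
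\begin{equation}\label{force}
W(f)^*M(v)^*XM(v)W(f)=M(v+v_f)^*XM(v+v_f).
\end{equation}
By \eqref{Mcont} this extends to all $f\in\cT$. For the distant future, displacing the field is the same as applying a force. We need two further facts.

(A) Every $v\in C_c^\infty(\R;\R^2)$ equals $v_f$ on the whole line for some $f\in\cT$. Indeed, take
\[
\overline{\hat f_b(\omega)}=\frac{i\,\hat v_b(\omega)\,\hat g_b(\omega)}{S_b(\omega)+S_b(-\omega)} .
\]

(B) Let $\cT'$ be the real span of the translates of the complex conjugates $\bar g_b$. The Fourier transform of $\bar g_b$ is $\sqrt{S_b(-\omega)}$, and $S_b(\omega)S_b(-\omega)$ is even. So $v_f=0$ for $f\in\cT'$, and by \eqref{force} these $W(f)$ commute with $\mathcal X$. The complex span of $\cT'$ is dense in $\fk$, so the vectors $W(f)\Omega$ with $f\in\cT'$ are total in $\cF$. This is where positivity of the temperatures enters.

\begin{prop}\label{extreme}
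Let $X\in\mathcal X$, and let $z_-$ and $z_+$ be the endpoints of its spectrum. There are $X_\infty\in\mathcal X$ and nonzero $\varphi_\pm\in\fh$ such that
\[
(X_\infty-z_\pm)M(v)(\varphi_\pm\otimes\Omega)=0\qquad\text{for all }v\in\cC .
\]
\end{prop}

\begin{proof}
Choose unit vectors $\xi_j^\pm\in\cD$ with $\langle\xi_j^\pm,X\xi_j^\pm\rangle\to z_\pm$. By Theorem \ref{recur} we can choose $s_j\to\infty$ so fast that both sequences $\psi_j^\pm=\bU(s_j)\xi_j^\pm$ are tight, and $e^{-\theta s_j}\|G^{1/2}\xi_j^\pm\|\to0$. Passing to a subsequence, we may assume that their states converge in trace norm on each $\cA_R$, and that $\tau_{-s_j}(X)\to X_\infty\in\mathcal X$ weakly.

The two signs are treated alike, and we drop the index. Put $Z=X-z_-$ or $Z=z_+-X$, so that $Z\ge0$. Let $Z_j=\tau_{-s_j}(Z)$, and let $Z_\infty$ be its weak limit.

\emph{Step 1: external forces.} We show that for every $v\in\cC$
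\begin{equation}\label{null}
\|Z_j^{1/2}M(v)\psi_j\|\to0 .
\end{equation}
By \eqref{Mcont} and tightness we may assume $v\in C_c^\infty(0,\infty)$. Take $f$ as in (A). Since $M(v(\cdot-s))=\tau_s(M(v))$, \eqref{force} shows that the norm in \eqref{null} equals $\|Z^{1/2}W(f_{s_j})\xi_j\|$.

Given $\epsilon>0$, use (B) to choose a finite linear combination $B$ of operators $W(f')$, $f'\in\cT'$, with $\|(W(f)-B)\Omega\|\le\epsilon$. Its translates $B_s=e^{is\cL_0}Be^{-is\cL_0}$ commute with $Z$. Hence
\[
\|Z^{1/2}W(f_{s_j})\xi_j\|\le\|B\|\,\|Z^{1/2}\xi_j\|+2\|(W(f_{s_j})-B_{s_j})\xi_j\| .
\]
The first term tends to zero. For $f'\in\cT$ and a unit vector $\xi$, differentiating $\langle\xi,W(\lambda f'_s)\xi\rangle$ in $\lambda$ gives
\[
\big|\langle\xi,W(f'_s)\xi\rangle-e^{-\|f'\|^2/2}\big|\le2\|a(f'_s)\xi\|\le Ce^{-\theta s}\|G^{1/2}\xi\| .
\]
So the second term tends to $2\|(W(f)-B)\Omega\|\le2\epsilon$. This proves \eqref{null}.

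\emph{Step 2: resetting the field.} By \eqref{force} and \eqref{null}, $Z_j^{1/2}M(v)B\psi_j\to0$ whenever $B$ is a linear combination of operators $W(f)$ with $f$ compactly supported in $x<R$. These combinations are $\sigma$-strongly dense in the bounded operators on $\cF_R$, and the states of the $\psi_j$ converge in trace norm on $\cA_R$. So the same holds for every bounded $B$ on $\cF_R$.

Take $B_l=|\Omega\rangle\langle e_l|$, where $(e_l)$ is an orthonormal basis of $\cF_R$. The series $\sum_l\|B_l\psi_j\|^2$ converges uniformly in $j$. Therefore the states $\sigma_j=\sum_lB_l|\psi_j\rangle\langle\psi_j|B_l^*$ satisfy $\sigma_j(M(v)^*Z_jM(v))\to0$.

Let $\rho_j$ be the reduced state of the chain in $\psi_j$, and let $\rho=\lim\rho_j$. On $\cA_R$ the state $\sigma_j$ coincides with $\rho_j\otimes|\Omega\rangle\langle\Omega|$. Resetting modes to the vacuum increases neither $\langle G\rangle$ nor trace distances. So tightness and Lemma \ref{local} show that these two states give the same expectation to $M(v)^*Z_jM(v)$, up to an error which vanishes when $j\to\infty$ and then $R\to\infty$. Thus
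\[
(\rho\otimes|\Omega\rangle\langle\Omega|)\big(M(v)^*Z_\infty M(v)\big)=0 .
\]
Since $Z_\infty\ge0$, any eigenvector $\varphi$ of $\rho$ with positive eigenvalue has the required property.
\end{proof}

\begin{prop}\label{irred}
Let $\fn_s$, $s\ge0$, be closed subspaces of $\fh$ with $\fn_0\ne\{0\}$. Suppose that $\bU^v(u)(\fn_s\otimes\cF)\subset\fn_{s+u}\otimes\cF$ for all $s,u\ge0$ and $v\in\cC$. Then the subspaces $e^{isH_S}\fn_s$ increase with $s$, and their union is dense in $\fh$.
\end{prop}

\begin{proof}
We use Chernoff's formula \cite{Ch}: if $K(u)$ is a strongly continuous family of contractions with $K(0)=1$, and $K'(0)=-iH$ on a core of a self-adjoint operator $H$, then $K(u/r)^r\to e^{-iuH}$ strongly.

Take the force $v=(\lambda,0)$ on $[0,1]$. Let $K(u)$ be the partial vacuum expectation of $\bU^v(u)$. For $u\le1$ it maps $\fn_s$ into $\fn_{s+u}$, and $K'(0)=-i(H_S+\lambda q_1)$ on $C_c^\infty$. Hence
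\[
e^{-iu(H_S+\lambda q_1)}\fn_s\subset\fn_{s+u}.
\]
The case $\lambda=0$ shows that the spaces $e^{isH_S}\fn_s$ increase. Let $\fn$ be the closure of their union.

The operator $e^{i(s+u)H_S}e^{-iu(H_S+\lambda q_1)}e^{-isH_S}$ maps $e^{is_0H_S}\fn_{s_0}$ into $\fn$ whenever $s\ge s_0$. Since $H_S$ has discrete spectrum, $e^{is_jH_S}\to1$ strongly along some sequence $s_j\to\infty$. The operator therefore preserves $\fn$ for every real $s$. Put $\lambda=\alpha/u$ and let $u\to0$. We find that $\fn$ is invariant under the von Neumann algebra $\mathcal B$ generated by the operators $e^{isH_S}e^{-i\alpha q_1}e^{-isH_S}$, $s,\alpha\in\R$.

It remains to show that $\mathcal B$ contains all bounded operators. Note that $\mathcal B$ is invariant under the dynamics of $H_S$. Suppose that it contains the functions of $q_1,\dots,q_j$. Then it contains
\[
e^{isH_S}e^{-i\alpha q_j/s}e^{-isH_S}e^{i\alpha q_j/s}=e^{-i\alpha^2/2s}\,e^{isH_S}e^{-i(sH_S+\alpha p_j)}.
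\]
Letting $s\to0$ gives $e^{-i\alpha p_j}\in\mathcal B$. Next put $H'=e^{ip_j}H_Se^{-ip_j}$. Then
\[
e^{isH_S}e^{-isH'}=(e^{isH_S}e^{ip_j}e^{-isH_S})e^{-ip_j}\in\mathcal B .
\]
By Chernoff's formula, $e^{-is(H'-H_S)}\in\mathcal B$. For $j<n$, the difference $H'-H_S$ equals $-\kappa_jq_{j+1}$ plus a function of $q_1,\dots,q_j$. So $\mathcal B$ contains the functions of $q_{j+1}$. By induction it contains all Weyl operators of the chain.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\emph{Loss of memory.} Let $X\in\mathcal X$, and take $z_\pm$ and $X_\infty$ from Proposition \ref{extreme}. For $s\ge0$ define
\[
\cN_s^\pm=\{\xi:\ (\tau_{-s}(X_\infty)-z_\pm)M(v)\xi=0\ \text{ for all }v\in\cC\}.
\]
The operator $\tau_{-s}(X_\infty)-z_\pm$ is semidefinite. So \eqref{force} shows that $\cN_s^\pm$ is invariant under all $W(f)$ with $f\in\cT$. Since the Fock representation is irreducible, $\cN_s^\pm=\fn_s^\pm\otimes\cF$ for some closed subspace $\fn_s^\pm\subset\fh$. Proposition \ref{extreme} gives $\fn_0^\pm\neq\{0\}$. Concatenating controls gives $\bU^v(u)\cN_s^\pm\subset\cN_{s+u}^\pm$. By Proposition \ref{irred}, both families $e^{isH_S}\fn_s^\pm$ increase and have dense union.

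If $z_-\ne z_+$, then $\cN_s^-$ and $\cN_s^+$ lie in different eigenspaces of $\tau_{-s}(X_\infty)$. The two families are then orthogonal for every $s$, which is impossible. Hence $X$ is a scalar. It follows that for any two unit vectors $\psi,\psi'$,
\begin{equation}\label{forget}
\langle\psi,\tau_t(Y)\psi\rangle-\langle\psi',\tau_t(Y)\psi'\rangle\to0 .
\end{equation}

\emph{Convergence.} Fix a unit vector $\psi$ and put $\mathsf y(t)=\langle\psi,\tau_t(Y)\psi\rangle$. Choose $t_j\to\infty$ and $s_j\to\infty$ such that $\mathsf y(t_j)\to\liminf\mathsf y$ and $\mathsf y(t_j+s_j)\to\limsup\mathsf y$. The sequence $\bU(s_j)\psi$ is tight by Theorem \ref{recur}. After passing to a subsequence, its states converge in trace norm on each $\cA_R$. Lemma \ref{local} then gives
\[
\sup_{t\ge0}|\mathsf y(t+s_j)-\mathsf y(t+s_i)|\to0\qquad\text{as }i,j\to\infty .
\]
For fixed $i$, \eqref{forget} with $\psi'=\bU(s_i)\psi$ gives $\mathsf y(t_j+s_i)-\mathsf y(t_j)\to0$. Therefore $\limsup\mathsf y=\liminf\mathsf y$. By \eqref{forget} the limit does not depend on $\psi$, and we call it $\omega_+(Y)$.

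By tightness, every sequence of times tending to infinity has a subsequence along which the state converges in trace norm on $\cA_R$. The limit must be $\omega_+$. So $\omega_+$ is normal on $\cA_R$, and \eqref{conv} holds for vector states. It extends to all normal states by taking convex combinations.

Finally, for $f\in\cT$ and $R\ge0$,
\[
\|(W(f)-W(\one_{x<R}f))\xi\|\le3\,\|\one_{x>R}\,e^{\theta x}f\|\,\|G^{1/2}\xi\| .
\]
As $R\to\infty$, this tends to zero uniformly on each $\cK_E$. The last assertion of the theorem now follows from \eqref{conv} and Theorem \ref{recur}. \qed

\end{document}
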